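# Tensor products of maximal injective subalgebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if $B\subset M$ and $C\subset N$ are maximal injective von Neumann subalgebras of II$_1$ factors, then $B\overline{\otimes}C$ is maximal injective in $M\overline{\otimes}N$. This answers a question raised by Popa in 1983. The result extends to infinite tensor products. It also holds for arbitrary von Neumann algebras with separable predual, provided one of the two subalgebras is with expectation. The proofs are based on the bimodule decomposition of the ambient algebra over the subalgebra.

## 1. Introduction

Every injective subalgebra of a von Neumann algebra is contained in a maximal one, but maximality is hard to verify. The first concrete examples were the generator MASAs of the free group factors [P81d]. In that paper Popa asked whether the tensor product of maximal injective subalgebras $B\subset M$, $C\subset N$ of II$_1$ factors is maximal injective in $M\overline{\otimes}N$.

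The answer is known to be positive in the following cases:

- when $C=N$ is an injective factor (Ge and Kadison [GK96]), or any injective algebra and $M$ has separable predual (Strătilă and Zsidó [SZ99]);
- when $C$ has atomic center (Fang [F07]);
- for tensor products of generator MASAs (Shen [Sh06]);
- when $B,C$ are of type I and one of them has the asymptotic orthogonality property (Cameron, Fang, Ravichandran and White [CFRW09]).

Also, the criterion of Boutonnet and Carderi for subalgebras coming from subgroups passes to direct products [BC15]. To our knowledge, the general case of two subalgebras with diffuse centers has remained open, even for MASAs. We settle it here.

**1.1. Theorem.** *Let $B\subset M$ and $C\subset N$ be inclusions of von Neumann algebras. Assume one of the following:*

*(i) $M$ and $N$ are tracial, for instance II$_1$ factors, not necessarily separable;*

*(ii) $M$ and $N$ have separable preduals, and the center of $C$ lies in the centralizer of a faithful normal state on $N$.*

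*If $B$ and $C$ are maximal injective, then $B\overline{\otimes}C$ is maximal injective in $M\overline{\otimes}N$.*

*Moreover, if $B$ is maximal injective and $C$ merely satisfies $C'\cap N\subset C$, then any injective von Neumann algebra $P$ with $B\overline{\otimes}C\subset P\subset M\overline{\otimes}N$ is contained in $B\overline{\otimes}N$.*

Here *tracial* means endowed with a faithful normal trace state $\tau$. Condition (ii) imposes nothing on the position of $B$ in $M$. The condition on the center holds when $C$ is the range of a faithful normal conditional expectation. It also holds when the center of $C$ is atomic. So the theorem contains the results of [SZ99] and [F07] in the separable case. Its last part gives:

**1.2. Corollary.** *For $n\geq1$, let $M_n$ have separable predual and let $\varphi_n$ be a faithful normal state on $M_n$. Let $B_n\subset M_n$ be maximal injective and the range of a $\varphi_n$-preserving conditional expectation. Then $\overline{\otimes}_nB_n$ is maximal injective in $\overline{\otimes}_n(M_n,\varphi_n)$.*

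The difficulty is to rule out "diagonal" intermediate algebras, which meet each leg of the tensor product in the given subalgebra only. In the tracial case we can locate all such algebras, whether injective or not. Denote by $\mathcal I(B)\subset L^2M$ the closed span of the $B$-bimodules that have finite dimension as right $B$-modules. We call it the *compact part* of $L^2M$.

**1.3. Theorem.** *Let $B\subset M$ and $N$ be tracial. Let $P$ be a von Neumann algebra with $B\otimes1\subset P\subset M\overline{\otimes}N$ and $(\mathrm{id}\otimes\tau)(P)\subset B$. Then $P\subset\mathcal I(B)\overline{\otimes}L^2N$. In particular, if $B$ is coarse or mixing in $M$, or is a singular MASA of a II$_1$ factor, then $P\subset B\overline{\otimes}N$.*

This already solves the problem for MASAs (see 4.3). It also applies to properties other than injectivity, such as the Haagerup property or weak amenability:

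**1.4. Corollary.** *Let $\mathcal C$ be a class of II$_1$ factors closed under isomorphism and under passing to II$_1$ subfactors. Let $B\subset M$, $C\subset N$ be irreducible inclusions of II$_1$ factors, with $\mathcal I(B)=L^2B$. Assume that no strictly larger subfactor of $M$, respectively of $N$, belongs to $\mathcal C$. Then no subfactor of $M\overline{\otimes}N$ strictly containing $B\overline{\otimes}C$ belongs to $\mathcal C$.*

Our approach has some resemblance to Popa's work on coarse decomposition [P18]. There an inclusion is controlled through the von Neumann algebra generated by the left and right multiplications by an AFD subalgebra. The control is achieved by making elements of the subalgebra almost 2-independent from given vectors, while keeping certain conditional expectations small. In our problem the subalgebras are given, so the iteration in [P18] plays no role, but both of these ingredients have analogues here.

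Theorem 1.3 comes from playing 2-independence against the smallness of conditional expectations. For Theorem 1.1 we use the left-right algebra of the center $Z=L^\infty(X)$ of $C$, which is $L^\infty(X\times X)$ for a suitable measure. An element of $P$ then becomes a kernel on $X\times X$, whose entries are possibly unbounded operators. We show that each entry intertwines two representations of a certain algebra, and that maximality of $B$ forces it to be affiliated with $B$. The algebra in question is obtained by an argument of Fang [F07], whose result corresponds to countable $X$. Measures on $X\times X$ of this kind are a familiar invariant for MASAs (see e.g. [NS02]).

Section 2 collects some preliminaries, Section 3 contains the two technical lemmas, and Section 4 proves the results above. In Section 5 we discuss the one case that we do not settle, in which neither center satisfies the condition in (ii).

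## 2. Some preliminaries

All subalgebras are unital. We write $(M)_1$ for the unit ball of $M$ and $\mathcal U(M)$ for its unitary group. For basics we refer to [AP17] and [T].

**2.1. Injectivity.** We use the following standard facts (see Section 6 in [C76], and [AP17]).

(a) An algebra is injective if and only if its commutant is. Tensor products and weak closures of directed unions of injective algebras are injective.

(b) The range of a conditional expectation, normal or not, on an injective algebra is injective. In particular, so is the fixed point algebra of an abelian group of automorphisms of an injective algebra. So is any subalgebra of an injective tracial algebra.

(c) A direct integral of von Neumann algebras on a separable Hilbert space is injective if and only if almost all its fibers are.

(d) A subalgebra $P$ of a tracial algebra $M$ is injective if and only if there is a $P$-central state on $\mathcal B(L^2M)$ that restricts to $\tau$ on $M$.

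**2.2. Maximality and commutants.** Let $B\subset M\subset\mathcal B(K)$, with $B$ maximal injective in $M$. By 2.1(a), the only injective von Neumann algebra between $M'$ and $B'$ is $B'$ itself. The next lemma is a form of the known fact that such a subalgebra contains its groupoid normalizers (cf. [P81d], [F07]).

**2.2.1. Lemma.** *$1^\circ$ An automorphism of $B'$ that fixes $M'$ pointwise is trivial. In particular, $B'\cap M\subset B$.*

*$2^\circ$ Let $\pi_1,\pi_2$ be representations on $K$ of a unital C$^*$-algebra $\mathcal Q$, with $\pi_1(\mathcal Q)''=\pi_2(\mathcal Q)''=B'$. Assume they agree on a $^*$-subalgebra whose image generates $M'$. Then $(\pi_1\oplus\pi_2)(\mathcal Q)'\subset\mathbb M_2(B)$.*

*Proof.* $1^\circ$ The fixed point algebra is injective and contains $M'$, so it equals $B'$. Applying this to $\mathrm{Ad}\,w$, for $w\in\mathcal U(B'\cap M)$, gives $w\in B$.

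$2^\circ$ It is enough to show that if $\pi_1(T)s=s\pi_2(T)$ for all $T\in\mathcal Q$, then $s\in B$. Such an $s$ commutes with $M'$, so $s\in M$. Let $s=v|s|$ be its polar decomposition. Then $v\in M$ is again an intertwiner, and $|s|$, $e=v^*v$, $f=vv^*$ lie in $B$.

By taking weak closures we get $vB'v^*=B'f$. Let $z,z'$ be the central supports of $e,f$ in $B$. Since $B'z\simeq B'e$ and $B'z'\simeq B'f$, there is an isomorphism $\beta:B'z\to B'z'$ with
$$\beta(Tz)v=vT,\qquad T\in B'.$$
As $v\in M$, we have $\beta(Tz)=Tz'$ for $T\in M'$.

Suppose $z_1\leq z$ is a central projection such that $z_2=\beta(z_1)$ is orthogonal to $z_1$. Then
$$T\mapsto\beta(Tz_1)+\beta^{-1}(Tz_2)+T(1-z_1-z_2)$$
is an automorphism of $B'$ that fixes $M'$ pointwise. By $1^\circ$, $z_1=0$.

Now let $p\leq z$ be any central projection. The previous paragraph applies to $z_1=p(1-\beta(p))$ and to $z_1=\beta^{-1}(\beta(p)(1-p))$, and gives $\beta(p)=p$. In particular $z'=z$. So $\beta$, extended by the identity on $B'(1-z)$, is an automorphism of $B'$ fixing $M'$. By $1^\circ$ it is trivial. Thus $v$ commutes with $B'$, and $s=v|s|\in B$. $\square$

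**2.3. A field of representations.** Let $M\subset\mathcal B(K)$ and $N\subset\mathcal B(H)$, with $K,H$ separable. Let $B\subset M$ be maximal injective. Let $C\subset N$ satisfy $C'\cap N\subset C$, so that $Z=C'\cap N$ is the center of $C$.

Write $Z=L^\infty(X,\mu)$, with $X$ compact metrizable. We identify elements of $\mathcal B(K)\overline{\otimes}Z$ with bounded measurable maps $X\to\mathcal B(K)$. Any separable C$^*$-subalgebra $\mathcal Q\subset\mathcal B(K)\overline{\otimes}Z$ then disintegrates into representations $\pi_t:\mathcal Q\to\mathcal B(K)$, $t\in X$.

The first half of the next proof follows the argument of [F07].

**2.3.1. Lemma.** *Let $P$ be injective, with $B\overline{\otimes}C\subset P\subset M\overline{\otimes}N$. There exist a separable unital C$^*$-algebra $\mathcal Q\subset\mathcal B(K)\overline{\otimes}Z$ commuting with $P$, and a conull set $X_0\subset X$, such that*
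$$(\pi_{t'}\oplus\pi_t)(\mathcal Q)'\subset\mathbb M_2(B),\qquad\forall\,t,t'\in X_0.$$

*Proof.* Put $Q=P'\cap(\mathcal B(K)\overline{\otimes}N)$. It contains $M'\otimes1$. It commutes with $B\otimes1$, $1\otimes C$ and $1\otimes N'$, so $Q\subset B'\overline{\otimes}Z$.

Since $P'$ is injective, there is a conditional expectation $\Phi:\mathcal B(K\otimes H)\to P'$. As $1\otimes N'\subset P'$, the map $\Phi$ preserves the commutant of $1\otimes N'$. So it maps the injective algebra $B'\overline{\otimes}Z$ onto $Q$, and $Q$ is injective.

The commutant of $Q\vee(1\otimes Z)$ is the fixed point algebra of $\mathcal U(1\otimes Z)$ acting on $Q'$. Hence $Q\vee(1\otimes Z)$ is injective as well.

Choose a separable, weakly dense, unital C$^*$-subalgebra $\mathcal M_0\subset M'$. Then choose a separable, weakly dense C$^*$-subalgebra $\mathcal Q\subset Q$ containing $\mathcal M_0\otimes1$. We have
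$$Q\vee(1\otimes Z)=\int_X^\oplus\pi_t(\mathcal Q)''\,\mathrm d\mu(t).$$
For $t$ in a conull set $X_0$, we have $\pi_t(T\otimes1)=T$ for $T\in\mathcal M_0$, and $\pi_t(\mathcal Q)''$ is an injective algebra between $M'$ and $B'$. Thus $\pi_t(\mathcal Q)''=B'$ for $t\in X_0$, and Lemma 2.2.1 applies. $\square$

**2.4. The compact part.** Let $B\subset M$ be tracial, and let $(\langle M,e_B\rangle,\mathrm{Tr})$ be the basic construction. The projection $f$ onto $\mathcal I(B)$ is the supremum of the projections of finite trace in $B'\cap\langle M,e_B\rangle$ (cf. Section 2 in [P03]).

If $\xi\in L^2M$ satisfies $E_B(\xi^*\xi)\leq1$, then $T_\xi=\xi e_B\xi^*$ is a positive contraction in $\langle M,e_B\rangle$, with
$$\mathrm{Tr}(T_\xi)=\|\xi\|_2^2,\qquad\mathrm{Tr}(uT_\xi u^*T_\xi)=\|E_B(\xi^*u\xi)\|_2^2,\quad u\in\mathcal U(B).\tag{2.4.1}$$
Such vectors span a dense subspace of any closed right $B$-submodule of $L^2M$.

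Suppose there is a net $u_i\in\mathcal U(B)$ with $\|E_B(xu_iy)\|_2\to0$ for all $x,y\in M\ominus B$. Then $\mathcal I(B)=L^2B$, by the intertwining criterion of [P03]. Such a net exists when $B$ is mixing, hence when it is coarse (2.6.3 in [P18]). It also exists when $B$ is a singular MASA of a II$_1$ factor [SSWW07].

## 3. Two technical lemmas

The first lemma is an averaged counterpart of the local step in [P18] (Lemma 3.1 there). Its part (a) says that conditional expectations are small, and its part (b) is the 2-independence.

**3.1. Lemma.** *Let $B\subset M$ and $N$ be tracial. Let $\xi\in L^2M\ominus\mathcal I(B)$ satisfy $E_B(\xi^*\xi)\leq1$, and let $\zeta\in L^2(M\overline{\otimes}N)$. Denote by $\zeta_0$ the projection of $\zeta$ onto the space of vectors commuting with $B=B\otimes1$. There are finitely supported probability measures $\mu_n$ on $\mathcal U(B)$ such that*
$$\int\|E_B(\xi^*u\xi)\|_2^2\,\mathrm d\mu_n(u)\to0,\tag{a}$$
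$$\int\langle u\zeta u^*,\zeta\rangle\,\mathrm d\mu_n(u)\to\|\zeta_0\|_2^2.\tag{b}$$

*Proof.* Let $\mathcal U(B)$ act by conjugation on $L^2(\langle M,e_B\rangle,\mathrm{Tr})\oplus L^2(M\overline{\otimes}N)$. The closed convex hull of the orbit of $(T_\xi,\zeta)$ contains the projection $(T_0,\zeta_0)$ of this vector onto the invariant vectors.

The operator $T_0$ is positive, commutes with $B$, and is supported under $1-f$. Its spectral projections for the intervals $[c,\infty)$, $c>0$, have finite trace, so they also lie under $f$. Hence $T_0=0$.

Take convex combinations of the orbit that converge to $(0,\zeta_0)$. Pairing the first coordinate with $T_\xi$ and using (2.4.1) gives (a). Pairing the second with $\zeta$ gives (b). $\square$

The second lemma requires no trace. It shows that an operator commuting with a field of representations is determined by what happens at pairs of points.

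**3.2. Lemma.** *Let $N$ have separable predual, and let $\varphi$ be a faithful normal state on $N$. Let $Z=L^\infty(X,\mu)$ be an abelian subalgebra of the centralizer of $\varphi$, with $X$ compact metrizable and $\mu$ given by $\varphi$. Let $B\subset\mathcal B(K)$ be a von Neumann algebra, with $K$ separable. Let $\mathcal Q\subset\mathcal B(K)\overline{\otimes}Z$ be a separable unital C$^*$-algebra such that*
$$(\pi_{t'}\oplus\pi_t)(\mathcal Q)'\subset\mathbb M_2(B)$$
*for all $t,t'$ in a conull set $X_0$. Then*
$$\mathcal Q'\cap(\mathcal B(K)\overline{\otimes}N)\subset B\overline{\otimes}N.$$

*Proof.* Represent $N$ on $H=L^2(N,\varphi)$, with cyclic vector $\Omega$ and modular conjugation $J$. For $a\in Z$ put $L(a)=a$ and $R(a)=Ja^*J\in N'$. Since $Z$ lies in the centralizer of $\varphi$,
$$R(a)\Omega=a\Omega.\tag{1}$$
The commuting normal representations $L,R$ have a joint spectral measure on $X\times X$. For a bounded Borel function $h$ on $X\times X$, we write $h(L,R)$ for the corresponding operator, and we put $h^\flat(t,t')=h(t',t)$.

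Fix $x\in\mathcal Q'\cap(\mathcal B(K)\overline{\otimes}N)$ and $y\in N'$. Define a finite measure $\nu$ on $X\times X$ by
$$\int h\,\mathrm d\nu=\langle h(L,R)y\Omega,y\Omega\rangle+\langle h^\flat(L,R)y^*\Omega,y^*\Omega\rangle.$$
Both marginals of $\nu$ are absolutely continuous with respect to $\mu$, so $X_0\times X_0$ is $\nu$-conull. The formulas
$$Uh=h(L,R)y\Omega,\qquad Vh=h^\flat(L,R)y^*\Omega$$
define contractions $U,V:L^2(\nu)\to H$.

Let $\mathcal D$ be the space of bounded Borel maps $\zeta:X\to K$. We view these as vectors in $K\otimes\overline{Z\Omega}\subset K\otimes H$. To each $\zeta\in\mathcal D$ we associate two elements of $L^2(\nu;K)$:
$$\zeta^r(t,t')=\zeta(t'),\qquad S\zeta=(1\otimes U^*)x\zeta.$$
Let $\mathcal G\subset L^2(\nu;K)\oplus L^2(\nu;K)$ be the closed span of the pairs $(h\zeta^r,hS\zeta)$, for $h\in L^\infty(\nu)$ and $\zeta\in\mathcal D$. This is the graph of the kernel of $x$, as the next two facts show.

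*Fact* 1. If $(0,\theta)\in\mathcal G$, then $\theta=0$.

For $\kappa\in K$, put $g_\kappa=(1\otimes V^*)x^*(\kappa\otimes\Omega)\in L^2(\nu;K)$. We claim that
$$\langle hS\zeta,\kappa\otimes1\rangle=\langle h\zeta^r,g_\kappa\rangle,\qquad\forall\,h\in L^\infty(\nu),\ \zeta\in\mathcal D.\tag{2}$$

Assume first that $h(t,t')=a(t)a'(t')$ and $\zeta=\kappa_0\otimes c\,\Omega$, with $a,a',c\in Z$. The operators $y$, $R(a)$ and $R(a')$ lie in $N'$, so they commute with $x$ and with $x^*$. Using (1) twice, we get
$$\begin{aligned}
\langle hS\zeta,\kappa\otimes1\rangle
&=\langle(1\otimes a)\,x(\kappa_0\otimes a'c\,\Omega),\ \kappa\otimes y\Omega\rangle\\
&=\langle\kappa_0\otimes a'c\,y^*\Omega,\ x^*(\kappa\otimes a^*\Omega)\rangle\\
&=\langle\kappa_0\otimes L(a'c)R(a)y^*\Omega,\ x^*(\kappa\otimes\Omega)\rangle\\
&=\langle h\zeta^r,g_\kappa\rangle.
\end{aligned}$$

Both sides of (2) are linear and weak$^*$ continuous in $h$. So (2) holds for all $h$ when $\zeta$ is a simple function. Any $\zeta\in\mathcal D$ is a bounded pointwise limit of simple functions $\zeta_n$. By dominated convergence, $S\zeta_n\to S\zeta$ and $\zeta_n^r\to\zeta^r$ in $L^2(\nu;K)$. This proves (2).

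It follows that any $(\theta_0,\theta)\in\mathcal G$ satisfies $\langle h\theta,\kappa\otimes1\rangle=\langle h\theta_0,g_\kappa\rangle$ for all $h$ and $\kappa$. Fact 1 is the case $\theta_0=0$.

*Fact* 2. $\mathcal G$ is invariant under $b\oplus b$, for every $b\in B'$.

For $T\in\mathcal B(K)\overline{\otimes}Z$, let $T^l$ and $T^r$ be the operators on $L^2(\nu;K)$ with fibers $T(t)$ and $T(t')$ at the point $(t,t')$. The maps $T\mapsto T^l$ and $T\mapsto T^r$ are normal, because the marginals of $\nu$ are absolutely continuous. We have $(1\otimes U^*)T=T^l(1\otimes U^*)$ for elementary tensors $T$, and hence for all $T$.

If $T\in\mathcal Q$, then $T$ commutes with $x$ and preserves $\mathcal D$. Therefore
$$(T\zeta)^r=T^r\zeta^r,\qquad S(T\zeta)=T^lS\zeta.$$
So the projection $e$ onto $\mathcal G$ commutes with $L^\infty(\nu)$ and with $T^r\oplus T^l$, for all $T\in\mathcal Q$.

Thus $e$ is decomposable. Since $\mathcal Q$ is separable, $e(t,t')$ commutes with $(\pi_{t'}\oplus\pi_t)(\mathcal Q)$ for $\nu$-almost every $(t,t')$. By hypothesis, $e(t,t')\in\mathbb M_2(B)$ almost everywhere. This proves Fact 2.

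Now let $b\in B'$ and $\zeta=\kappa_0\otimes\Omega$. The pair $(b\zeta^r,S(b\zeta))$ lies in $\mathcal G$ by definition, and $(b\zeta^r,bS\zeta)$ lies in $\mathcal G$ by Fact 2. By Fact 1, $bS\zeta=S(b\zeta)$. Pairing with $\kappa\otimes1$ and using $U1=y\Omega$, we obtain
$$\langle[b\otimes1,x](\kappa_0\otimes\Omega),\ \kappa\otimes y\Omega\rangle=0.$$

Here $y\in N'$ was arbitrary, and $N'\Omega$ is dense in $H$. So $[b\otimes1,x]$ vanishes on $K\otimes\Omega$. It commutes with $1\otimes N'$, so it is zero. Hence $x$ commutes with $B'\overline{\otimes}N'$, that is, $x\in B\overline{\otimes}N$. $\square$

## 4. Maximality in tensor products

We first prove the last part of Theorem 1.1.

**4.1. Theorem.** *Assume (i) or (ii) of 1.1. Let $B\subset M$ be maximal injective and let $C'\cap N\subset C$. If $P$ is injective and $B\overline{\otimes}C\subset P\subset M\overline{\otimes}N$, then $P\subset B\overline{\otimes}N$.*

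*Proof.* Under (ii), Lemma 2.3.1 provides an algebra $\mathcal Q$ that commutes with $P$ and satisfies the hypothesis of Lemma 3.2. That lemma gives $P\subset B\overline{\otimes}N$.

We reduce (i) to (ii). Fix $x\in P$. We will find separable subalgebras $M_0\subset M$ and $N_0\subset N$, with $x\in M_0\overline{\otimes}N_0$, such that:

(1) $B_0=B\cap M_0$ is maximal injective in $M_0$;

(2) $C_0=C\cap N_0$ satisfies $C_0'\cap N_0\subset C_0$.

This is enough. Indeed, $P\cap(M_0\overline{\otimes}N_0)$ is injective and contains $B_0\overline{\otimes}C_0$, so case (ii) gives $x\in B_0\overline{\otimes}N_0$. Start with countable subsets of $M$ and $N$ such that $x$ lies in the tensor product of the von Neumann algebras they generate.

To obtain (1), note first that for a finite set $F\subset B$, the set of $m\in(M)_1$ with $W^*(F,m)$ injective is $\|\ \|_2$-closed. Indeed, let $m_n\to m$, and let $\psi_n$ be states as in 2.1(d) for the algebras $W^*(F,m_n)$. Then
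$$|\psi_n(mT-Tm)|\leq2\|m-m_n\|_2\,\|T\|,\qquad T\in\mathcal B(L^2M).$$
So any weak$^*$ limit point of $(\psi_n)_n$ restricts to $\tau$ on $M$ and is $W^*(F,m)$-central.

Call a subset of $(M)_1$ *excluded* if there is a finite set $F\subset B$, called a *witness*, such that $W^*(F,m)$ is non-injective for all $m$ in the subset. If $m\in(M)_1\setminus B$, then $W^*(B,m)$ is non-injective. By 2.1(a), so is $W^*(F,m)$ for some finite $F\subset B$. Thus $m$ has an excluded $\|\ \|_2$-neighborhood.

Enlarge the initial subset of $M$, in countably many steps, to a countable $\mathbb Q[i]$-$^*$-algebra $\mathcal M_0$ with the following property: $\mathcal M_0$ contains a witness for each excluded open ball of $(M)_1$ that has rational radius and center in $\mathcal M_0$. Put $M_0=\mathcal M_0''$. By Kaplansky's theorem, each $m\in(M_0)_1\setminus B$ lies in one of these balls. So $W^*(B_0,m)$ is non-injective, which proves (1).

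To obtain (2), put $Z=C'\cap N\subset C$. For $y\in N$, the element $E_Z(y)$ lies in the $\|\ \|_2$-closed convex hull of $\{uyu^*\}$, where $u$ runs over some countable subset of $\mathcal U(C)$. Enlarge the initial subset of $N$ to a countable $\mathbb Q[i]$-$^*$-algebra $\mathcal N_0$ that contains such a subset for each $y\in\mathcal N_0$. Put $N_0=\mathcal N_0''$.

If $y'\in C_0'\cap N_0$ and $y\in\mathcal N_0$, then these unitaries commute with $y'$. Hence $\|y'-E_Z(y)\|_2\leq\|y'-y\|_2$. Letting $y\to y'$ gives $y'\in Z\cap N_0\subset C_0$. $\square$

*Proof of Theorem* 1.1. Let $B$ and $C$ be maximal injective, and let $P\supset B\overline{\otimes}C$ be injective. By Lemma 2.2.1, $C'\cap N\subset C$. So Theorem 4.1 gives $P\subset B\overline{\otimes}N$.

Now apply Theorem 4.1 again, to the maximal injective inclusion $C\subset N$ and the trivial inclusion $B\subset B$. This is legitimate, since the center of $B$ lies in the centralizer of every state on $B$. We get $P\subset B\overline{\otimes}C$. Finally, $B\overline{\otimes}C$ is injective by 2.1(a). $\square$

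*Proof of Corollary* 1.2. The algebra $\overline{\otimes}_nB_n$ is injective by 2.1(a). Let $P$ be an injective subalgebra containing it. Fix $n$, and put $N=\overline{\otimes}_{k\neq n}M_k$ and $C=\overline{\otimes}_{k\neq n}B_k$.

Let $y\in C'\cap N$. The state-preserving expectation of $y$ onto a finite subproduct of the $M_k$ commutes with the corresponding product of the $B_k$. By Lemma 2.2.1 and the commutation theorem, it lies in $C$. These expectations converge to $y$, so $C'\cap N\subset C$.

Since $C$ is the range of a state-preserving expectation, its center lies in the centralizer of the product state. Theorem 4.1 therefore gives $P\subset B_n\overline{\otimes}N$.

So every element of $P$ is fixed by $E_{B_n}\otimes\mathrm{id}$, for all $n$. It is then fixed by $E_{B_1}\otimes\cdots\otimes E_{B_n}\otimes\mathrm{id}$. These maps converge pointwise to the expectation onto $\overline{\otimes}_nB_n$, so $P=\overline{\otimes}_nB_n$. $\square$

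We now turn to arbitrary intermediate algebras.

**4.2.** *Proof of Theorem* 1.3. Let $x\in(P)_1$, and let $\xi\in L^2M\ominus\mathcal I(B)$ satisfy $E_B(\xi^*\xi)\leq1$. Put $\zeta=x(\xi^*\otimes1)$.

For $u\in\mathcal U(B)$, the element $b_u=(\mathrm{id}\otimes\tau)(x^*ux)$ lies in $(B)_1$, by hypothesis. Hence
$$\langle u\zeta u^*,\zeta\rangle=\tau(x^*ux\,\xi^*u^*\xi)=\tau\big(b_u\,E_B(\xi^*u^*\xi)\big),$$
and so
$$|\langle u\zeta u^*,\zeta\rangle|\leq\|E_B(\xi^*u\xi)\|_2.$$
Integrate this inequality against the measures of Lemma 3.1. By (a) and (b), we get $\zeta_0=0$.

The elements of $1\otimes N$ commute with $B$, so $\zeta\perp1\otimes N$. This means that $x\perp\xi\otimes N$. The vectors $\xi$ span a dense subspace of $L^2M\ominus\mathcal I(B)$, so $x\in\mathcal I(B)\overline{\otimes}L^2N$. The last assertion of the theorem follows from 2.4. $\square$

*Proof of Corollary* 1.4. Let $P\in\mathcal C$ be an intermediate subfactor. Since $C$ is irreducible, averaging over $\mathcal U(1\otimes C)$ shows that
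$$(\mathrm{id}\otimes\tau)(P)\otimes1=P\cap(M\otimes1).$$
This is a factor that belongs to $\mathcal C$ and contains $B\otimes1$, so it equals $B\otimes1$. By Theorem 1.3, $P\subset B\overline{\otimes}N$.

The splitting theorem of [GK96] states that, for a factor $B$, any von Neumann algebra between $B\otimes1$ and $B\overline{\otimes}N$ has the form $B\overline{\otimes}N_0$. So $P=B\overline{\otimes}N_0$, where $N_0\in\mathcal C$ contains $C$. Thus $N_0=C$. $\square$

**4.3. Remarks.** $1^\circ$ For maximal injective MASAs $B,C$ in separable II$_1$ factors, Theorem 1.3 gives a second proof of Theorem 1.1. Let $P\supset B\overline{\otimes}C$ be injective. Averaging over $\mathcal U(1\otimes C)$ gives
$$E_{M\overline{\otimes}C}(P)=P\cap(M\overline{\otimes}C),$$
and this equals $B\overline{\otimes}C$ by 2.1(c). So $(\mathrm{id}\otimes\tau)(P)\subset B$. The MASA $B$ is singular, by Lemma 2.2.1, so $P\subset B\overline{\otimes}N$. By symmetry, $P=B\overline{\otimes}C$.

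$2^\circ$ The compact part cannot be dropped from Theorem 1.3. Let $M=N=B\rtimes G$, for an outer action of a non-trivial group $G$ on a II$_1$ factor $B$. Let $P$ be generated by $B\overline{\otimes}B$ and the unitaries $u_g\otimes u_g$. Then $(\mathrm{id}\otimes\tau)(P)=B$, but $P\not\subset B\overline{\otimes}N$.

## 5. On subalgebras without expectation

Popa's question makes sense for arbitrary von Neumann algebras, and we do not answer it in that generality. Lemma 2.3.1 needs no assumption on the center of $C$. However, the construction of the kernel in Lemma 3.2 depends on identity (1), which requires the center to lie in the centralizer of $\varphi$.

**5.1. Question.** *Let $B\subset M$ and $C\subset N$ be maximal injective subalgebras of properly infinite algebras with separable preduals. Assume that neither center lies in the centralizer of a faithful normal state. Is $B\overline{\otimes}C$ maximal injective in $M\overline{\otimes}N$?*

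Our results do constrain a possible counterexample.

**5.2. Proposition.** *Let $B\subset M$ and $C\subset N$ be maximal injective, with $M,N$ having separable preduals, and let $Z$ be the center of $C$. If $P$ is injective and $B\overline{\otimes}C\subset P\subset M\overline{\otimes}N$, then $P\cap(1\otimes Z)'=B\overline{\otimes}C$.*

*Proof.* Put $N_0=Z'\cap N$. Then $C$ is maximal injective in $N_0$. Also, $Z$ is central in $N_0$, so it lies in the centralizer of every state on $N_0$. The algebra $P\cap(1\otimes Z)'$ is injective by 2.1(b), and it lies between $B\overline{\otimes}C$ and $M\overline{\otimes}N_0$. Theorem 1.1 applies. $\square$
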